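\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gap}{\operatorname{gap}}
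\newcommand{\dist}{\operatorname{dist}}

\title[Simple spectrum and eigenvalue relations]{Simplicity of spectrum and absence of eigenvalue relations for polynomials in discrete random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every nonconstant noncommutative polynomial in independent $n\times n$ matrices with i.i.d.\ subgaussian, possibly discrete, entries has distinct eigenvalues with probability at least $1-Ce^{-n^c}$.

This is a special case of a general principle. Take finitely many polynomials in Wigner matrices, i.i.d.\ matrices and their adjoints, and a closed semialgebraic relation among a bounded number of their eigenvalues. If the relation has probability zero for Gaussian entries, then for subgaussian entries
$$
\PP(\text{the relation holds up to an error }\epsilon)\leq n^C\epsilon^c+Ce^{-n^c}.
$$
In particular, no fixed algebraic relation holds among the eigenvalues, or the singular values, of a random sign matrix. The main step is a comparison theorem: down to scale $e^{-n^c}$, the joint law of finitely many log-determinants is dominated by its counterpart for an ensemble whose entries have a density.
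\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a large square matrix with independent entries. If the entries have a density, every nontrivial algebraic condition on $A$ fails almost surely. If they are discrete, say uniform on $\{-1,1\}$, each statement of this kind has so far needed a proof of its own. Invertibility is due to Koml\'os \cite{Kom}, and Rudelson and Vershynin \cite{RV} made it quantitative for all subgaussian laws; for symmetric matrices see \cite{CTV,Ver,CJMS}. Simplicity of the eigenvalues was proved for symmetric matrices by Tao and Vu \cite{TV}, with gap estimates in \cite{NTV,CJMS2}, and for i.i.d.\ matrices by Ge \cite{Ge} and by Luh and O'Rourke \cite{LO}. Vu \cite{Vu} asked whether the singular values are simple as well. Han \cite{Han} proved this for i.i.d.\ matrices (see also \cite{CLOS}), and in the same paper ruled out linear relations between two real eigenvalues. The symmetric case of Vu's question is treated in \cite{HanSym,VuSym}.

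These two results of \cite{Han} concern the quadratic polynomials $A^TA$ and $(A-\lambda_1)(A-\lambda_2)$, and each has a long proof adapted to its polynomial. They suggest two general questions.
\begin{enumerate}
\item Does an arbitrary nonconstant polynomial in discrete i.i.d.\ matrices have simple spectrum with high probability?
\item Suppose that a relation among boundedly many eigenvalues has probability zero for Gaussian matrices. Must it be unlikely for discrete matrices?
\end{enumerate}
We answer both questions affirmatively. We know of no earlier proof of (1) even for the product of two sign matrices.

\subsection{Simplicity of the spectrum for polynomials}

All entries in this paper are $n^{-1/2}$ times subgaussian variables whose laws do not depend on $n$. A \emph{real i.i.d.\ matrix} has centered real entries of positive variance. A \emph{complex i.i.d.\ matrix} has centered entries whose law is not supported on a line. A \emph{real Wigner matrix} is symmetric, with i.i.d.\ centered entries of positive variance above the diagonal and an independent i.i.d.\ diagonal. A \emph{complex Wigner matrix} is the Hermitian analogue, in which the real and imaginary parts of an off-diagonal entry are independent and both have positive variance.

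Write $\operatorname{cond}(\mathsf P)$ for the infimum of $\|V\|\|V^{-1}\|$ over all $V$ that diagonalize $\mathsf P$.

\begin{theorem}\label{thm:simple}
Let $\mathsf P$ be a fixed nonconstant noncommutative polynomial, with complex coefficients, in independent matrices, each of which is real i.i.d., complex i.i.d.\ or complex Wigner. Adjoints of the complex i.i.d.\ matrices may occur as further variables. There are $C,c>0$ such that for all $n$ and all $\epsilon>0$, each of the following events has probability at most $n^C\epsilon^c+Ce^{-n^c}$:
\begin{enumerate}
\item two eigenvalues of $\mathsf P$, counted with multiplicity, are within distance $\epsilon$;
\item $\operatorname{cond}(\mathsf P)\geq1/\epsilon$.
\end{enumerate}
The same bound holds for the event that two singular values of $\mathsf P$ are within distance $\epsilon$, provided that either all the matrices are complex, or all the matrices and coefficients are real.
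\end{theorem}

Real Wigner matrices and transposes are missing from this statement for an algebraic reason: the nonzero eigenvalues of $(A-A^T)^2$ are always repeated. The next theorem covers these matrices too, and shows that identities of this kind are the only obstruction.

\subsection{Arbitrary relations between eigenvalues}

We use one model for all the ensembles. Fix signs $\kappa_1,\dots,\kappa_d\in\{\pm1\}$, and let $\XX_n$ be the space of tuples $Z=(Z_1,\dots,Z_d)$ of real $n\times n$ matrices with $Z_j^T=\kappa_jZ_j$. Its \emph{coordinates} are the free entries on and above the diagonal. Distances in $\XX_n$ are Euclidean in these coordinates, and $\|Z\|=\max_j\|Z_j\|_{op}$.

\begin{definition}\label{def:model}
Let $\xi\in\R^d$ be a centered subgaussian vector with invertible covariance. Let $\zeta=\xi-\xi'$, where $\xi'$ is an independent copy of $\xi$, and assume that $(\kappa_j\zeta_j)_j$ has the same law as $\zeta$. A random element of $\XX_n$ is a \emph{Wigner family} if the vectors $(\sqrt nX_j(a,b))_j$, $a\leq b$, are independent, have the law of $\xi$ for $a<b$, and have a fixed subgaussian law for $a=b$. A \emph{shifted Wigner family} is the sum of a Wigner family and a deterministic $D\in\XX_n$ with $\|D\|\leq K$, where $K$ is a constant.
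\end{definition}

Split a matrix into real and imaginary parts, and split these into symmetric and skew parts. This turns any independent collection of the four ensembles above into a Wigner family $X$. A polynomial in those matrices, their transposes and their adjoints becomes a polynomial in $X$.

Fix nonconstant $P_1,\dots,P_q\in\C\langle x_1,\dots,x_d\rangle$ and $k\geq1$. For $Z\in\XX_n$, let $\Spec(Z)\subset\C^{qk}$ consist of the arrays $(z_{p,i})$ such that $\prod_{i\leq k}(t-z_{p,i})$ divides $\det(t-P_p(Z))$ for every $p$. Thus we select $k$ eigenvalues of each matrix, respecting multiplicities. A \emph{relation} is a closed semialgebraic set $\cZ\subset\C^{qk}=\R^{2qk}$. Put
$$
\gap(Z)=\dist(\Spec(Z),\cZ),\qquad \mathfrak B_n=\{Z\in\XX_n:\gap(Z)=0\}.
$$

\begin{theorem}\label{thm:main}
Let $X$ be a shifted Wigner family. There are $C,c>0$, depending only on the entry laws, $K$, $P_1,\dots,P_q$, $k$ and $\cZ$, with the following property. For every $n$ such that $\mathfrak B_n$ has Lebesgue measure zero, and every $\epsilon\geq0$,
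$$
\PP(\gap(X)\leq\epsilon)\leq n^C\epsilon^c+Ce^{-n^c}.
$$
\end{theorem}

The hypothesis says that the relation has probability zero for Gaussian matrices. If $\cZ$ is the zero set of a polynomial $F$ in the $z_{p,i}$, a single example verifies it, because the product of $F$ over all selections of eigenvalues is a polynomial in $Z$. For instance, if one tuple $Z\in\XX_n$ makes the spectrum of $P(Z)$ simple, then the spectrum of $P(X)$ is simple with probability at least $1-Ce^{-n^c}$. For a single matrix we get the following.

\begin{corollary}\label{cor:single}
Let $A$ be a real or complex i.i.d.\ or Wigner matrix with eigenvalues $\lambda_1,\dots,\lambda_n$, and let $F\neq0$ be a polynomial in $k$ variables. Then
$$
\PP\big(|F(\lambda_{i_1},\dots,\lambda_{i_k})|\leq\epsilon\text{ for some distinct }i_1,\dots,i_k\big)\leq n^C\epsilon^c+Ce^{-n^c}.
$$
The same holds for the singular values. If $A$ is complex i.i.d., then $F$ may also involve the conjugates of its variables. If $A$ is real i.i.d., then with probability at least $1-Ce^{-n^c}$ its eigenvalues in the closed upper half plane have distinct moduli.
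\end{corollary}

For example, the $n(n-1)$ differences $\lambda_i-\lambda_j$ of a symmetric sign matrix are distinct with high probability, and are separated by an inverse power of $n$.

\begin{remark}
Our error term is $e^{-n^c}$ rather than $e^{-cn}$, and our powers of $n$ and $\epsilon$ are not sharp. For the particular events studied in \cite{Han,CJMS2,LO}, the estimates of those papers are stronger. We do not know whether Theorem \ref{thm:main} holds with an exponential error.
\end{remark}

\subsection{Multi-point invertibility: comparison with a continuous ensemble}

Theorem \ref{thm:main} follows from a comparison theorem. For a polynomial $f$ and $\delta\geq0$ put
$$
u_\delta(f,Z)=\log\det\big(f(Z)^*f(Z)+\delta^2\big).
$$
Fix $R>0$, and let $\mathcal Q$ be the set of products of between one and $k$ factors of the form $P_p-z$ with $|z|\leq R$.

\begin{theorem}\label{thm:compare}
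Let $X$ be a shifted Wigner family and fix $N\geq1$. There is $c_0>0$ such that the following holds for large $n$, with $T=\exp(n^{c_0})$. There is a random $\Gamma\in\XX_n$, independent of $X$, whose coordinates are i.i.d., lie in $[-1/n,1/n]$, and have density at most $2n^6$, such that
$$
\E F\big((u_{\delta_i}(f_i,X))_{i\leq N}\big)\leq2\,\E F\big((u_{\delta_i}(f_i,X+\Gamma))_{i\leq N}\big)+T^{-1}
$$
for all $f_i\in\mathcal Q$, all $\delta_i\in[T^{-1},n^{-1}]$, and all $T$-Lipschitz functions $F:\R^N\to[0,T]$.
\end{theorem}

The noise has polynomially bounded density, while $F$ may resolve scales as fine as $e^{-n^{c_0}}$. By Fact \ref{fact:cutoff} below, for at most $N/2$ polynomials $f_i\in\mathcal Q$ and any $\epsilon_i\in[T^{-1},n^{-2}]$,
\begin{equation}\label{eq:multipoint}
\PP\big(\sigma_{min}(f_i(X))\leq\epsilon_i\ \forall i\big)\leq2\,\PP\big(\sigma_{min}(f_i(X+\Gamma))\leq6\sqrt n\epsilon_i\ \forall i\big)+T^{-1}.
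\end{equation}
So joint small ball estimates at several points pass from continuous to discrete entries with the same powers of $\epsilon_i$, however close the points are.

\subsection{Difficulties, ideas of the proof and related work}

Three difficulties arise.

The first is that we do not know where in the spectrum a relation will occur. The usual remedy is a union bound over a grid of locations. This requires small ball estimates with sharp exponents, and those exponents depend on the polynomial and on its symmetries. We instead integrate over the locations against the regularized eigenvalue density. This weight has total mass $O(n)$ and is itself a function of log-determinants, so Theorem \ref{thm:compare} transfers it along with the event. Any positive exponent is then enough, and the \L ojasiewicz inequality in bounded dimension supplies one.

The second is to produce continuous noise from discrete entries. After linearization \cite{HT}, the determinants depend on two given rows and columns only through a Schur complement of bounded size. We show that the law of this Schur complement is smooth in the direction of a change of one entry. The decoupling inequality of \cite{CTV} reduces this to showing that solutions of $M(X)w=(\text{a sparse vector})$, where $M$ is a linear pencil, are far from every lattice. For a general pencil this is false, since $M(X)^{-1}$ may be a polynomial in $X$. We isolate an algebraic condition that excludes this (Definition \ref{def:test}), and show that every nonconstant polynomial has a linearization satisfying it.

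The third is that the components of $w$ can be almost linearly dependent, for instance when two spectral parameters are close. In \cite{Han} this is handled by stratifying according to the overlap of two vectors. We orthonormalize the components instead. This conjugates the pencil by badly conditioned matrices, but our condition is expressed through determinants and survives the operation.

The net arguments use the least common denominator of Rudelson and Vershynin \cite{RV,RV2}, and Vershynin's device \cite{Ver} of taking all the randomness from a thin off-diagonal block. Least singular values of polynomials in matrices with a density were studied in \cite{CGH,HanBrown,HanAdj}, in order to prove convergence to the Brown measure; see also \cite{CKMYZ}. The dimension count in Lemma \ref{lem:excluded}(a) is a version of one in \cite{HanBrown}. For integer matrices, relations between eigenvalues can also be approached through the Galois group of the characteristic polynomial \cite{Eb}. That approach is of a different nature and is not used here.

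\subsection{Organization of the paper}
Section \ref{sec:relations} deduces Theorem \ref{thm:main} from Theorem \ref{thm:compare}. Section \ref{sec:structure} proves the structure theorem for solutions of linear pencils, and Section \ref{sec:smoothing} uses it to prove Theorem \ref{thm:compare}. Section \ref{sec:aux} contains the deterministic lemmas and the proofs of Theorem \ref{thm:simple} and Corollary \ref{cor:single}.

\section{Absence of eigenvalue relations}\label{sec:relations}

Throughout, $c,C>0$ depend only on the fixed data and may change from line to line, and $n$ is large. The standard norm bound for subgaussian matrices gives a constant $K_0$ such that
$$
\cK=\{\|X\|\leq K_0\}
$$
has probability at least $1-e^{-n}$ for every shift with $\|D\|\leq K+1$. Since $\|\Gamma\|\leq1$, this bound also applies to $X+\Gamma$. Choose $R$ so that $\|P_p(Z)\|\leq R-2$ whenever $\|Z\|\leq K_0$, and let $\DD=\{z\in\C:|z|\leq R-1\}$. We write $s_h(\cdot)$ for the $h$-th \emph{smallest} singular value.

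\subsection{First reductions}

For $z\in\C^{qk}$, $p\leq q$ and nonempty $I\subset[k]$, put $f_{z,p,I}=\prod_{i\in I}(P_p-z_{p,i})$.

\begin{fact}\label{fact:kernel}
We have $z\in\Spec(Z)$ if and only if $s_{|I|}(f_{z,p,I}(Z))=0$ for all $p$ and $I$.
\end{fact}

\begin{proof}
A number $\lambda$ is an eigenvalue of $\mathsf P$ of algebraic multiplicity at least $h$ exactly when $\dim\ker(\mathsf P-\lambda)^h\geq h$. These kernels are linearly independent for different $\lambda$.
\end{proof}

\begin{fact}\label{fact:cutoff}
There is a $C$-Lipschitz function $\chi_{h,\eta}(f,Z)\in[0,1]$ of the two numbers $u_\eta(f,Z)$ and $u_{2\eta}(f,Z)$ such that
$$
\mathbf 1\{s_h(f(Z))\leq\eta/(2\sqrt h)\}\leq\chi_{h,\eta}(f,Z)\leq\mathbf 1\{s_h(f(Z))\leq3\sqrt n\eta\}.
$$
\end{fact}

\begin{proof}
The quantity $(u_{2\eta}-u_\eta)/\log4$ is the sum of $\log_4\frac{x^2+4}{x^2+1}$ over $x=s_i(f(Z))/\eta$. Each term lies between $\max(0,1-x^2)$ and $\min(1,3/x^2)$. The sum is therefore at least $h-1/4$ on the first event, and at most $h-2/3$ off the second. Compose it with a piecewise linear cutoff.
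\end{proof}

The continuous ensemble is handled by the next three lemmas, which are proved in Section \ref{sec:geom}.

\begin{lemma}\label{lem:tube}
Let $H\neq0$ be a real polynomial of degree at most $b$ on $\R^N$. If $x$ has independent coordinates with densities at most $\rho$, then $\PP(\dist(x,\{H=0\})\leq\eta)\leq8b^3N^{3/2}\rho\eta$.
\end{lemma}

\begin{lemma}\label{lem:hypersurface}
If $\mathfrak B_n$ has measure zero, then it lies in the zero set of a nonzero polynomial of degree at most $n^C$.
\end{lemma}

In the third lemma it is essential that the exponents do not depend on $n$.

\begin{lemma}\label{lem:backward}
Let $0<\eta\leq c$.
\begin{enumerate}
\item Let $\|Z\|\leq K_0$ and $z\in\cZ$, with all $|z_{p,i}|\leq R$. If $s_{|I|}(f_{z,p,I}(Z))\leq\eta$ for all $p$ and $I$, then $\dist(Z,\mathfrak B_n)\leq C\eta^c$.
\item There is a set $\mathcal S_\eta\subset\DD$ of area at most $C\eta^c$ with the following property. If $z\in\DD\setminus\mathcal S_\eta$, $\|Z\|\leq K_0$ and $s_1(P_p(Z)-z)\leq\eta$, then $Z$ is within distance $C\eta^c$ of some $Z'\in\XX_n$ with $\det(P_p(Z')-z)=0$.
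\end{enumerate}
\end{lemma}

For the rest of this section we assume Theorem \ref{thm:compare}, with $N=5qk+2q2^k$.

\begin{proposition}\label{prop:area}
There is $c_1>0$ such that for $T^{-1}\leq\eta\leq n^{-2}$ and every $p$,
$$
\E\operatorname{area}\{z\in\DD:s_1(P_p(X)-z)\leq\eta\}\leq n^C\eta^{c_1}+CT^{-1}.
$$
\end{proposition}

\begin{proof}
Put $\eta'=6\sqrt n\eta$, and take $z\in\DD\setminus\mathcal S_{\eta'}$ with $z\neq P_p(0)$. The polynomial $|\det(P_p(Z)-z)|^2$ has degree at most $Cn$ and does not vanish at $Z=0$. Conditionally on $X$, the coordinates of $X+\Gamma$ are independent with densities at most $2n^6$. Lemmas \ref{lem:backward}(2) and \ref{lem:tube} therefore give
$$
\PP\big(s_1(P_p(X+\Gamma)-z)\leq\eta'\big)\leq n^C\eta^c+e^{-n}.
$$
Apply \eqref{eq:multipoint} and integrate over $z$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} assuming Theorem \ref{thm:compare}}\label{sec:mainproof}

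We may assume that $T^{-c_2}\leq\epsilon\leq n^{-2}$, where $c_2>0$ is a small constant. Indeed, the bound is trivial for larger $\epsilon$, and follows by monotonicity for smaller $\epsilon$. Fix $A_0\geq2$ with $A_0c_1\geq5$, and put $\eta=\epsilon^{A_0}$ and $\delta=\eta^2$. Let $\mathcal G$ be the event that $\cK$ holds and that, for every $p$,
$$
\operatorname{area}\{z\in\DD:s_1(P_p(X)-z)\leq\eta\}\leq\epsilon^4n^{-3}.
$$
Proposition \ref{prop:area} and Markov's inequality give $\PP(\mathcal G^c)\leq n^C\epsilon$.

\medskip\noindent\textbf{Step 1. A weight that locates the eigenvalues.}
Fix $p$ and $Z$, and abbreviate $u_\delta(z)=u_\delta(P_p-z,Z)$. With $B=P_p(Z)-z$ we have
$$
\Delta u_\delta=4\delta^2\operatorname{tr}\big[(B^*B+\delta^2)^{-1}(BB^*+\delta^2)^{-1}\big]\in[0,4n\delta^{-2}].
$$
Since $u_\delta=2n\log|z|+O(1)$ at infinity, $\Delta u_\delta$ has total mass $4\pi n$. Moreover,
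$$
u_\delta=\log\left|\det\begin{pmatrix}i\delta&B\\B^*&i\delta\end{pmatrix}\right|,
$$
so the third derivatives of $u_\delta$ are at most $Cn\delta^{-3}$. Let $\rho_p(z,Z)$ be the five-point discrete Laplacian of $u_\delta$ at $z$ with mesh $\delta^4$, truncated to $[0,\delta^{-3}]$. Then $|\rho_p-\Delta u_\delta|\leq1$, and hence
\begin{equation}\label{eq:massupper}
\int_\DD\rho_p(z,Z)\,dz\leq Cn\qquad\text{for every }Z.
\end{equation}

Now take $Z=X$ and work on $\mathcal G$. We have $u_0(z)=2\sum_\lambda\log|z-\lambda|$, where $\lambda$ runs over the eigenvalues of $P_p(X)$, and $u_0\leq u_\delta\leq Cn$ on $\DD$. Both functions therefore have norm at most $Cn$ in $L^2(\DD)$. Where $s_1(P_p(X)-z)>\eta$, we have $u_\delta-u_0\leq n\eta^2$. On the remaining set we use the Cauchy--Schwarz inequality, and obtain
$$
\int_\DD|u_\delta-u_0|\leq C\epsilon^2n^{-1/2}.
$$
Let $\lambda$ be an eigenvalue. Test $\Delta u_\delta$ and $\Delta u_0$ against a bump function with values in $[0,1]$, which equals $1$ at $\lambda$, is supported in $|z-\lambda|\leq\epsilon$, and has Laplacian $O(\epsilon^{-2})$. Since $\Delta u_0$ has an atom of mass at least $4\pi$ at $\lambda$, this gives
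\begin{equation}\label{eq:masslower}
\int_{|z-\lambda|\leq\epsilon}\rho_p(z,X)\,dz\geq1\qquad\text{on }\mathcal G.
\end{equation}

\medskip\noindent\textbf{Step 2. A weighted count of approximate relations.}
For a large constant $C_1$, let $\cZ_\epsilon=\{z\in\DD^{qk}:\dist(z,\cZ)\leq C_1\epsilon\}$ and
$$
\Psi(Z)=\int_{\cZ_\epsilon}\ \prod_{p,i}\rho_p(z_{p,i},Z)\ \prod_{p,I}\chi_{|I|,C_1\epsilon}(f_{z,p,I},Z)\,dz.
$$
Suppose that $\mathcal G$ holds and that $\lambda\in\Spec(X)$ is within distance $\epsilon$ of $\cZ$. If $|z_{p,i}-\lambda_{p,i}|\leq\epsilon$ for all $p,i$, then $z\in\cZ_\epsilon$. By Fact \ref{fact:kernel} we also have $s_{|I|}(f_{z,p,I}(X))\leq C\epsilon$, so all the cutoffs equal $1$. Thus $\Psi(X)\geq1$ by \eqref{eq:masslower}.

In the other direction, $\Psi\leq(Cn)^{qk}$ everywhere by \eqref{eq:massupper}. Suppose that $\|Z\|\leq K_0$ and $\Psi(Z)>0$. Take a point at which the integrand is positive, and move it to the nearest point of $\cZ$. Lemma \ref{lem:backward}(1) then gives $\dist(Z,\mathfrak B_n)\leq C(\sqrt n\epsilon)^c$. By Lemmas \ref{lem:hypersurface} and \ref{lem:tube},
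$$
\E\Psi(X+\Gamma)\leq n^C(\epsilon^c+e^{-n}).
$$

\medskip\noindent\textbf{Step 3. Comparison.}
For fixed $z$, the integrand in $\Psi$ is a function of at most $N$ log-determinants. Its size and Lipschitz constant are at most $\delta^{-C}$, and $\delta^{-C}\leq T$ if $c_2$ is small. Apply Theorem \ref{thm:compare} for each $z$ and integrate. We get
$$
\PP(\gap(X)\leq\epsilon)\leq\PP(\mathcal G^c)+\E\Psi(X)\leq n^C\epsilon+2\,\E\Psi(X+\Gamma)+CT^{-1},
$$
which proves the theorem.\qed

\section{Arithmetic structure of solutions of linear pencils}\label{sec:structure}

\subsection{Linearization and the structure theorem}

A \emph{pencil} is a tuple $M=(M_0,\dots,M_d)$ of matrices of a common shape. For $Z\in\XX_n$, for a tuple $Y=(Y_0,\dots,Y_d)$ of square matrices, and for a subspace $V$, put
$$
M(Z)=M_0\otimes I+\sum_{j\geq1}M_j\otimes Z_j,\qquad M[Y]=\sum_{j\geq0}M_j\otimes Y_j,\qquad MV=\sum_{j\geq0}M_jV.
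$$
We call $V$ \emph{shrunk} if $\dim MV<\dim V$. We use the following standard description of full noncommutative rank, which goes back to Cohn; see \cite[Theorem 1.4]{GGOW}.

\begin{fact}\label{fact:ncrank}
Over $\R$ or $\C$, a square pencil $M$ has no shrunk subspace if and only if $M[Y]$ is invertible for some tuple $Y$ of square matrices over the same field.
\end{fact}

Our condition asks for invertibility at a tuple in which $Y_0$ is singular.

\begin{definition}\label{def:test}
Put $\kappa_0=1$. A \emph{test tuple} is a tuple $Y=(Y_0,\dots,Y_d)$ of real square matrices with $Y_j^T=\kappa_jY_j$, such that the compressions
$$
\big((g_a^TY_jg_{a'})_{a,a'\in\{1,2\}}\big)_{j\geq1},\qquad g_1,g_2\in\ker Y_0,
$$
span $\XX_2$. We let $\cF(Y,m)$ be the class of real square pencils of order at most $m$ with $\|M_j\|\leq m$ for all $j$ and $\|M[Y]^{-1}\|\leq m$.
\end{definition}

The next proposition is proved in Section \ref{sec:lin}.

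\begin{proposition}\label{prop:lin}
There are an integer $m$ and finitely many test tuples such that the following holds for large $n$. Given $f_1,\dots,f_N\in\mathcal Q$ and $\delta_i\in(0,1/n]$, there is a pencil $M=\bigoplus_iM^{(i)}$, belonging to $\cF(Y,m)$ for one of these tuples $Y$, such that for admissible $Z$ of every order (that is, for $Z\in\bigcup_{n'}\XX_{n'}$),
$$
\det M^{(i)}(Z)=e^{2u_{\delta_i}(f_i,Z)},\qquad\|M^{(i)}(Z)^{-1}\|\leq C\delta_i^{-2}(1+\|Z\|)^C.
$$
\end{proposition}

We regard $w\in\R^\ell\otimes\R^n$ as a sequence $w_1,\dots,w_n\in\R^\ell$, and write
$$
\|w\|^2=\frac1n\sum_b|w_b|^2,\qquad|\theta|_w^2=\frac1n\sum_b(\theta\cdot w_b)^2,\qquad\|x\|_\TT=\dist(x,\mathbb Z).
$$

\begin{theorem}\label{thm:structure}
Fix a test tuple $Y$ and an integer $m$. Put $\mu=n^{-1/(4m+12)}$ and $\alpha=\mu^{m+1}$, and fix a set $J$ of $\lceil\sqrt n\rceil$ indices. With probability at least $1-e^{-cn}$, the following holds for every $M\in\cF(Y,m)$, of order $\ell$ say, every $w$ such that $M(X)w$ vanishes outside $J$, and every $\theta\in\R^\ell$.
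\begin{enumerate}
\item For every index $a$ and every $\ell\times\ell$ block $G^Y_{st}$ of $M[Y]^{-1}$,
$$
|\theta\cdot G^Y_{st}(M(X)w)_a|\leq C\sqrt n\,|\theta|_w.
$$
\item If $1\leq|\theta|_w\leq e^{1/\mu}$, then $\sum_b\|\theta\cdot w_b\|_\TT^2\geq\alpha n$.
\end{enumerate}
The constants are uniform over shifts with $\|D\|\leq K+1$. The same statement, with the same proof, holds after deleting two indices outside $J$ from $X$.
\end{theorem}

We use tensorization in the following form (see \cite[Lemma 2.2]{RV}). Suppose that $r$ independent variables $\tau_a\geq0$ satisfy $\PP(\tau_a\leq t)\leq(Lt)^h$ for all $t\geq\epsilon$. Then $\PP(\sum_a\tau_a^2\leq C\epsilon^2r)\leq(C'L\epsilon)^{hr}$. This is Markov's inequality for $\exp(-\sum_a\tau_a^2/\epsilon^2)$. We also need a bound on characteristic functions.

\begin{fact}\label{fact:char}
Let $\theta_1,\dots,\theta_d\in\R^\ell$ and $w$ be deterministic, and put $\theta(\zeta)=(2\pi\sqrt n)^{-1}\sum_j\zeta_j\theta_j$. For $a\notin I$,
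$$
\Big|\E\exp\Big(i\sum_{b\in I}\sum_jX_j(a,b)\,\theta_j\cdot w_b\Big)\Big|\leq\exp\Big(-4\,\E_\zeta\sum_{b\in I}\|\theta(\zeta)\cdot w_b\|_\TT^2\Big),
$$
and the same holds with $X_j(b,a)$. For any Euclidean seminorm $|\cdot|_*$, with probability at least $c$,
$$
c\max_j|\theta_j|_*\leq\sqrt n\,|\theta(\zeta)|_*\leq C\max_j|\theta_j|_*.
$$
\end{fact}

\begin{proof}
By Definition \ref{def:model}, the symmetrization of $(\sqrt nX_j(a,b))_j$ has the law of $\zeta$ whether $a<b$ or $a>b$. The first claim follows from $|\phi|\leq e^{-(1-|\phi|^2)/2}$ and $1-\cos2\pi x\geq8\|x\|_\TT^2$. The second follows from the Paley--Zygmund and Markov inequalities, because $\zeta$ has invertible covariance.
\end{proof}

\subsection{Ruling out compressible directions}

Call $w$ \emph{isotropic} if $n^{-1}\sum_bw_bw_b^T=I_\ell$. Its empirical measure $\nu_w=n^{-1}\sum_b\delta_{w_b}$ then lies in the weakly compact set $\mathcal P_\ell$ of probability measures on $\R^\ell$ with second moment at most $\ell$. Write $\|\cdot\|_{J^c}$ for the norm $\|\cdot\|$ with the indices in $J$ left out.

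Let $M$ be a real $\ell'\times\ell$ pencil and let $\nu\in\mathcal P_\ell$. We say that $(M,\nu)$ is \emph{excluded} if there are $\epsilon,c>0$ and a weak neighborhood $\mathcal U$ of $\nu$ such that, for large $n$,
$$
\PP\big(\cK\text{ holds, and some isotropic }w\text{ has }\nu_w\in\mathcal U\text{ and }\|M(X)w\|_{J^c}\leq\epsilon\big)\leq e^{-cn}.
$$

\begin{lemma}\label{lem:excluded}
Let $V$ be the linear span of the support of $\nu$. The pair $(M,\nu)$ is excluded in each of the following cases:
\begin{enumerate}
\item[(a)] $\dim MV>\dim V$;
\item[(b)] $M_j\R^\ell\not\subset MV$ for some $j\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof the constants do not depend on $\epsilon$, which is chosen last. We take $\mathcal U$ so small that $\dist(w_b,V)<\epsilon$ for all but $\epsilon n$ indices. The projection of $w$ to $V^\perp$ is then within $2\epsilon$ of a vector $s$ from a fixed family of at most $e^{C\sqrt\epsilon n}$ vectors in $(V^\perp)^n$. Each such $s$ is supported on a set $J_s$ of at most $\epsilon n$ indices.

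\smallskip
\emph{Case (b).} Take a unit vector $\tau\perp MV$ with $M_j^T\tau\neq0$ for some $j\geq1$, and put $v_j=(\tau^TM_js_b)_b\in\R^n$. Since $\tau^TM_j$ vanishes on $V$, isotropy gives $\|v_j\|=|M_j^T\tau|+O(\epsilon)$. Hence $\sum_{j\geq1}\|v_j\|^2\geq c$. The approximate equation for $w$ shows that $\sum_{j\geq1}X_jv_j$ has norm at most $C\epsilon$ outside $J\cup J_s$.

For fixed $s$, the coordinates of this vector outside $J_s$ are independent. They have variance at least $c$ and centered fourth moment at most $C$. By symmetrization and the Paley--Zygmund inequality, each has modulus at least $c$ with probability at least $c$. By Chernoff's bound, the norm in question is at least $c$ with probability at least $1-e^{-cn}$. For small $\epsilon$, a union bound over $s$ finishes this case.

\smallskip
\emph{Case (a).} Put $U=\sum_{j\geq1}M_jV$, $h=\dim U$ and $V_1=\{x\in V:M_0x\in U\}$. Then $\dim MV=h+\dim V-\dim V_1$, so $\dim V_1\leq h-1$.

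Choose a basis of $V$ in the support of $\nu$. Around its elements take disjoint open balls $O_i\subset V$, so small that any choice of one point from each is a uniformly well conditioned basis. Fix $0<\gamma\leq1/(4h\ell)$ with $\nu(O_i)>2\gamma$ for all $i$. Let $v$ be the projection of $w$ to $V$. After shrinking $\mathcal U$, each $O_i$ contains $v_b$ for at least $2\gamma n$ indices.

Fix $s$ and condition on all entries of $X$ with an index in $J_s$. This determines $y=-M(X)s$. On $\cK$ we have
\begin{equation}\label{eq:inhom}
\|M(X)v-y\|_{J^c}\leq C\epsilon.
\end{equation}
Projecting to $U^\perp$ removes $X$ from this inequality:
\begin{equation}\label{eq:determined}
\|\Pi_{U^\perp}(M_0v-y)\|_{J^c}\leq C\epsilon.
\end{equation}
The map $\Pi_{U^\perp}M_0$ is injective on $V\cap V_1^\perp$. Consider the vectors $v\in V^n$ of norm at most $\sqrt\ell$ that satisfy \eqref{eq:determined} and the condition on the balls $O_i$. It follows that this set contains a $C\epsilon$-net of itself of size at most $(C/\epsilon)^{(h-1)n+\ell|J|}$. On $\cK$, some point of the net satisfies \eqref{eq:inhom}, with a larger constant.

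Fix a point $v$ of the net. Choose a set $I$, disjoint from $J_s$, made of $\lfloor\gamma n\rfloor$ indices with $v_b\in O_i$ for each $i$. Let $I'$ be the complement of $I\cup J\cup J_s$, so that $|I'|\geq(1-\frac1{2h})n$. Condition on all entries except those between $I$ and $I'$. The vectors $(M(X)v)_a$, $a\in I'$, are now independent. Up to a constant shift, each equals $\sum_{b\in I}\sum_{j\geq1}X_j(a,b)M_jv_b$. This is a sum of independent $U$-valued terms of subgaussian size $O(n^{-1/2})$ about their means, with total covariance at least $c$ on $U$. By the multivariate Berry--Esseen theorem, it lies in a given ball of radius $t\geq\epsilon$ with probability at most $Ct^h$, once $n$ is large. By tensorization, \eqref{eq:inhom} has probability at most $(C\epsilon)^{(h-1/2)n}$. The union bound over $s$ and $v$ gives
$$
e^{C\sqrt\epsilon n}(C/\epsilon)^{(h-1)n+\ell|J|}(C\epsilon)^{(h-1/2)n},
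$$
which is at most $e^{-n}$ for small $\epsilon$ and large $n$.
\end{proof}

We now renormalize. Let $M\in\cF(Y,m)$ and $w\neq0$, and let $W$ be the span of the vectors $w_b$. Since $M[Y]$ is injective, $\dim MW\geq\dim W$. Choose isomorphisms $L':\R^{\dim W}\to W$ and $L:MW\to\R^{\dim MW}$ such that
$$
\hat w=L'^{-1}w\ \text{ is isotropic},\qquad\hat M_j=LM_jL'\ \text{ satisfy }\ \sum_{j\geq0}\hat M_j\hat M_j^T=I.
$$
Then $\hat M(X)\hat w=L\,M(X)w$. We have no bounds on $L$ and $L'$, and we will not need any.

\begin{proposition}\label{prop:incomp}
With probability at least $1-e^{-cn}$, the event $\cK$ holds, and the following is true whenever $M\in\cF(Y,m)$, $w\neq0$ and $M(X)w$ vanishes outside $J$. The pencil $\hat M$ is square, $\|\hat M[Y]^{-1}\|\leq C$, and every unit vector $\theta$ satisfies
\begin{equation}\label{eq:nondeg}
\sum_{j\geq1}|\hat M_j^T\theta|^2\geq c,\qquad\#\{b:c\leq|\theta\cdot\hat w_b|\leq C\}\geq cn.
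\end{equation}
\end{proposition}

\begin{proof}
There are finitely many possible shapes $\ell'\times\ell$ for $\hat M$, all with $\ell'\geq\ell$. Fix one. Let $\mathcal N$ be the closure of the set of all pencils $\hat M$ of this shape obtained as above, from any $M\in\cF(Y,m)$ and any nonzero $w$ of any length. This set is compact. Call $(M,\nu)\in\mathcal N\times\mathcal P_\ell$ \emph{regular} if $\ell'=\ell$, the matrix $M[Y]$ is invertible, and the support of $\nu$ spans $\R^\ell$. Regularity is an open condition. We claim that every pair that is not regular is excluded. There are three cases.

\smallskip
\emph{The pencil has more rows than columns.} Here we use only the fact that $M\R^\ell=\R^{\ell'}$. If neither (a) nor (b) of Lemma \ref{lem:excluded} held, then $\R^{\ell'}=MV+M_0V^\perp$ would have dimension at most $\ell$. So the pair is excluded.

\smallskip
\emph{The pencil is square and has a shrunk subspace $V_0$.} Project the equations to $(MV_0)^\perp$. The projected equations involve only the projection of $w$ to $V_0^\perp$, which is isotropic. They form a pencil with orthonormal rows and more rows than columns. The previous case applies to this pencil and the projection of $\nu$.

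\smallskip
\emph{The pencil is square and has no shrunk subspace.} By Fact \ref{fact:ncrank}, some $M[Y']$ is invertible. Write $M=\lim_tL_tM^{t}L'_t$, where $M^{t}$ is the restriction of a pencil in $\cF(Y,m)$ to a subspace $W_t$, viewed as a map into its image. In orthonormal bases of these two spaces, $\|M^{t}_j\|\leq m$ and $\|M^{t}[Y]^{-1}\|\leq m$. For any tuple $Y''$ of order $r$,
$$
\det\big((L_tM^{t}L'_t)[Y'']\big)=(\det L_t\det L'_t)^r\det M^{t}[Y''].
$$
Taking $Y''=Y'$ shows that $|\det L_t\det L'_t|$ is bounded below. Taking $Y''=Y$ then shows that $M[Y]$ is invertible. Consequently
\begin{equation}\label{eq:surj}
\sum_{j\geq1}M_j\R^\ell=\R^\ell,
\end{equation}
because a vector $\tau$ orthogonal to this sum satisfies $(\tau\otimes g)^TM[Y]=0$ for every $g\in\ker Y_0$. If the pair is not regular, then $V\neq\R^\ell$. In that case (a) holds if $MV=\R^\ell$, and (b) holds otherwise. This proves the claim.

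\smallskip
On $\cK$, a small change in $M$ makes a small change in $M(X)w$, uniformly over isotropic $w$. So each excluded pair has a neighborhood in $\mathcal N\times\mathcal P_\ell$ that contains no pair $(\hat M,\nu_{\hat w})$ arising from an exact solution, except on an event of probability $e^{-cn}$. Finitely many such neighborhoods cover the compact set of pairs that are not regular. Hence, with probability $1-e^{-cn}$, all the pairs $(\hat M,\nu_{\hat w})$ lie in a fixed compact set of regular pairs.

On this compact set, $\|M[Y]^{-1}\|$ is bounded and \eqref{eq:surj} holds uniformly. Also $\int\min(1,(\theta\cdot x)^2)\,d\nu(x)\geq c$ for all unit $\theta$. Together with Markov's inequality, this gives \eqref{eq:nondeg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:structure}(1)]
We may assume $w\neq0$. On $MW$ we have $G^Y_{st}=L'\hat G^Y_{st}L$, where $\hat G^Y=\hat M[Y]^{-1}$. The quantity to be bounded is therefore $(L'^T\theta)\cdot\hat G^Y_{st}(\hat M(X)\hat w)_a$. Here $|L'^T\theta|=|\theta|_w$, $\|\hat G^Y_{st}\|\leq C$, and $|(\hat M(X)\hat w)_a|\leq C\sqrt n$ on $\cK$.
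\end{proof}

\subsection{A net for solutions with small least common denominator}

\begin{proof}[Proof of Theorem \ref{thm:structure}(2)]
By Proposition \ref{prop:incomp}, it suffices to consider pairs $(M,w)$ in which $M$ is square of order $\ell\leq m$ with $\sum_jM_jM_j^T=I$, the vector $w$ is isotropic, and \eqref{eq:nondeg} holds. We have dropped the hats.

Put $\mathsf d(\theta)=n^{-1}\sum_b\|\theta\cdot w_b\|_\TT^2$. By \eqref{eq:nondeg} there is $c_3\in(0,1/2)$ such that $\mathsf d(\theta)\geq c$ whenever $c_3\leq|\theta|\leq2c_3$. Define
$$
\operatorname{LCD}(w)=\inf\{|\theta|:|\theta|\geq c_3,\ \mathsf d(\theta)\leq\alpha\}\geq2c_3.
$$
Fix $B\in[2c_3,e^{1/\mu}]$, and let $\mathcal W_B$ be the set of pairs with $\operatorname{LCD}(w)\in[B,2B]$. We need $O(1/\mu)$ dyadic values of $B$. It is thus enough to bound by $e^{-n}$ the probability that $\cK$ holds and $\|M(X)w\|_{J^c}=0$ for some pair in $\mathcal W_B$. Put $\epsilon=\sqrt\alpha/B$. We will use that
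$$
\log(1/\epsilon)\leq2/\mu,\qquad\mu\alpha n=n^{3/4}/\mu.
$$

\medskip\noindent\textbf{Step 1. The net.}
For a pair in $\mathcal W_B$ there is $\theta$ with $|\theta|\in[B,2B]$ such that $(\theta\cdot w_b)_b$ is within $\sqrt\alpha$ of an integer vector in the norm $\|\cdot\|$. There are at most $(CB)^n$ such integer vectors. The integer vector, together with $\theta$ to accuracy $\sqrt\alpha$, determines one component of $w$ to accuracy $C\epsilon$. We specify $M$ and the other $\ell-1$ components of $w$ to accuracy $\epsilon$. Hence $\mathcal W_B$ contains a $C\epsilon$-net of itself of size at most
\begin{equation}\label{eq:netsize}
(C/\epsilon)^C(CB)^n(C/\epsilon)^{(\ell-1)n}\leq(C\sqrt\alpha)^n\epsilon^{-\ell n}.
\end{equation}
On $\cK$, an exact solution yields a point of the net with $\|M(X)w\|_{J^c}\leq C\epsilon$.

\medskip\noindent\textbf{Step 2. A small set of columns.}
Fix a point $(M,w)$ of the net. There is a set $I$ with $|I|\leq2\mu n$ such that
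$$
\sum_{b\in I}\|\theta\cdot w_b\|_\TT^2\geq\tfrac14\mu n\,\mathsf d(\theta)\qquad\text{for }c_3\leq|\theta|<B.
$$
To see this, include each index independently with probability $\mu$. For a single $\theta$ in this range, the inequality with $\frac12$ in place of $\frac14$ fails with probability at most $e^{-c\mu\alpha n}$. Both sides are $Cn$-Lipschitz in $\theta$, so it suffices to take a union bound over an $n^{-2}$-net, which has size at most $e^{C/\mu}$.

If $0<|\theta|<c_3$, choose an integer $t$ with $c_3\leq t|\theta|<2c_3$, and use $\|tx\|_\TT\leq t\|x\|_\TT$. Altogether,
$$
\sum_{b\in I}\|\theta\cdot w_b\|_\TT^2\geq c\mu n\min(|\theta|^2,\alpha)\qquad\text{for }|\theta|<B.
$$

\medskip\noindent\textbf{Step 3. The small ball estimate.}
Condition on all entries except those between $I$ and the complement of $I\cup J$. The vectors $(M(X)w)_a$, $a\notin I\cup J$, are then independent. For $|\tau|\leq1/\epsilon$, apply Fact \ref{fact:char} with $\theta_j=M_j^T\tau$. By \eqref{eq:nondeg}, with probability at least $c$ the vector $\theta(\zeta)$ has length comparable to $|\tau|/\sqrt n$, and $|\tau|/\sqrt n\leq B/\sqrt{\alpha n}=o(B)$. The characteristic function of $(M(X)w)_a$ at $\tau$ is therefore at most $\exp(-c\mu\min(|\tau|^2,\alpha n))$ in modulus. Esseen's inequality gives, for $t\geq\epsilon$,
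$$
\PP(|(M(X)w)_a|\leq t)\leq C(t/\sqrt\mu)^\ell+Ce^{-c\mu\alpha n}\leq C(t/\sqrt\mu)^\ell.
$$
There are at least $(1-3\mu)n$ such rows, and $\epsilon^{-\mu}\leq C$. By tensorization,
$$
\PP(\|M(X)w\|_{J^c}\leq C\epsilon)\leq(C\epsilon/\sqrt\mu)^{\ell n}.
$$
Multiplying by \eqref{eq:netsize} gives $(C\sqrt\alpha\,\mu^{-\ell/2})^n\leq(C\sqrt\mu)^n\leq e^{-n}$.
\end{proof}

\section{Comparison with a continuous ensemble}\label{sec:smoothing}

In this section we prove Theorem \ref{thm:compare}, by adding noise to one coordinate at a time. Let $M\in\cF(Y,m)$ be the pencil given by Proposition \ref{prop:lin}. We will apply Theorem \ref{thm:structure} to the class $\cF(Y,8dm^2)$, and $\mu,\alpha$ refer to that class. We choose $c_0$ so small that $n^{c_0}=o(1/\mu)$. Note that $\|M(Z)^{-1}\|\leq T^3$ whenever $\|Z\|\leq K_0+1$.

\subsection{Fourier decay for the Schur complement}

Fix a coordinate of $\XX_n$, and let $E$ be the corresponding basis vector. Choose a set $S$ of two indices such that $E$ is supported on $S\times S$. Let $X_S$ be the restriction of $X$ to $S\times S$, and let $X^\circ$ be $X$ with the indices in $S$ deleted. For $\omega=(a,j)\in S\times[d]$, put $x_\omega=(X_j(b,a))_{b\notin S}$. The objects $X_S$, $X^\circ$ and $x$ are independent.

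Put $G=M(X^\circ)^{-1}$. The Schur complement of $M(X^\circ)$ in $M(X+tE)$ is $M(X_S)-(Q(x)-t\Lambda)$, where $\Lambda=\sum_{j\geq1}M_j\otimes E_j$ and
\begin{equation}\label{eq:Q}
Q(x)_{aa'}=\sum_{i,j\geq1}\kappa_i\,(M_i\otimes x_{(a,i)}^T)\,G\,(M_j\otimes x_{(a',j)}),\qquad a,a'\in S.
\end{equation}
Both $Q(x)$ and $\Lambda$ lie in a real vector space of bounded dimension.

\begin{lemma}\label{lem:fourier}
Fix $C_2>0$. Suppose that $\|X^\circ\|\leq K_0$ and that $X^\circ$ satisfies the conclusions of Theorem \ref{thm:structure}. Then every real linear functional $\Theta$ with $|\Theta|\leq T^{C_2}$ and $|\Theta(\Lambda)|\geq n^2$ satisfies
$$
|\E_xe^{i\Theta(Q(x))}|\leq e^{-c\sqrt n}.
$$
\end{lemma}

\begin{proof}
\textbf{Step 1. Writing the quadratic form through one pencil.}
By \eqref{eq:Q},
$$
\Theta(Q(x))=\tfrac12\sum_{\omega,\omega'}x_\omega^TH_{\omega\omega'}x_{\omega'},\qquad H_{\omega\omega'}^T=H_{\omega'\omega},
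$$
where $H_{\omega\omega'}$ is obtained by applying a linear functional of norm at most $C|\Theta|$ to the first tensor factor of $G\oplus G^T$. The pencil $M'$ with $M'_j=\kappa_jM_j^T$ satisfies $M'(X^\circ)=M(X^\circ)^T$ and $M'[Y]=M[Y]^T$. Every linear functional on square matrices has the form $B\mapsto\sum_sv_s^TBe_s$. Let $\mathbf M$ be the direct sum of copies of $M\oplus M'$, one for each pair $(\omega',s)$. Then $\mathbf M\in\cF(Y,8dm^2)$, and
\begin{equation}\label{eq:H}
H_{\omega\omega'}=(\theta_\omega^T\otimes I)\,\mathbf M(X^\circ)^{-1}\,(v_{\omega'}\otimes I)
\end{equation}
for some vectors with $|\theta_\omega|\leq C|\Theta|$ and $|v_{\omega'}|\leq C$. These vectors do not depend on $X^\circ$. The same computation therefore applies when $G$ is replaced by $M[Y]^{-1}$ in \eqref{eq:Q}, and $\mathbf M(X^\circ)^{-1}$ by $G^Y=\mathbf M[Y]^{-1}$ in \eqref{eq:H}.

Make this replacement, and take $x_{(a,j)}=Y_jg_a$ with $g_a\in\ker Y_0$. Then $\sum_jM_j\otimes x_{(a,j)}=M[Y](I\otimes g_a)$, and similarly for the left factor in \eqref{eq:Q}. Hence
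$$
Q_{aa'}=(I\otimes g_a^T)M[Y](I\otimes g_{a'})=\sum_{j\geq1}(g_a^TY_jg_{a'})M_j.
$$
By the definition of a test tuple, $\Lambda$ is a linear combination of finitely many such matrices $Q$, with coefficients and vectors $g_a$ that depend only on $Y$ and the position of $E$ in $\XX_2$. It follows that
\begin{equation}\label{eq:lowerH}
n^2\leq|\Theta(\Lambda)|\leq C\max_{\omega,\omega',s,t}|\theta_\omega\cdot G^Y_{st}v_{\omega'}|.
\end{equation}

\medskip\noindent\textbf{Step 2. Decoupling.}
Let $y$ be the difference of two independent copies of the restriction of $x$ to $J$, extended by zero. Put
$$
w=\mathbf M(X^\circ)^{-1}\sum_{\omega'}v_{\omega'}\otimes y_{\omega'}.
$$
The Cauchy--Schwarz inequality in the variables outside $J$ gives
\begin{equation}\label{eq:decouple}
|\E_xe^{i\Theta(Q(x))}|^2\leq\E_y\Big|\E_x\exp\Big(i\sum_{b\notin J\cup S}\sum_\omega x_\omega(b)\,\theta_\omega\cdot w_b\Big)\Big|.
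\end{equation}
The vectors $\sqrt n\,y(b)\in\R^{2d}$, $b\in J$, are i.i.d.\ and subgaussian, with invertible covariance. Split them into groups of $2d$. Each group is a well conditioned basis with probability at least $c$. So, outside an event of probability $e^{-c\sqrt n}$, the Euclidean norm of $y$ is at most $1$ and
$$
\max_{b\in J}|\tau\cdot y(b)|\geq c|\tau|/\sqrt n\qquad\text{for all }\tau\in\R^{2d}.
$$
Fix such a $y$.

The vector $\mathbf M(X^\circ)w$ is supported on $J$, where it equals $\sum_{\omega'}y_{\omega'}(b)v_{\omega'}$. Use the last display with $\tau=(\theta_\omega\cdot G^Y_{st}v_{\omega'})_{\omega'}$. Theorem \ref{thm:structure}(1) then gives $|\theta_\omega\cdot G^Y_{st}v_{\omega'}|\leq Cn|\theta_\omega|_w$. Combining this with \eqref{eq:lowerH} and $\|w\|\leq CT^3$, we obtain
$$
cn\leq\max_\omega|\theta_\omega|_w\leq CT^{C_2+3}.
$$
Let the maximum be attained at $\omega=(a,j_0)$. Apply Fact \ref{fact:char} to column $a$, with the vectors $\theta_{(a,j)}$ and the seminorm $|\cdot|_w$. With probability at least $c$ we have $1\leq|\theta(\zeta)|_w\leq e^{1/\mu}$. In that case Theorem \ref{thm:structure}(2) gives
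$$
\sum_{b\notin J\cup S}\|\theta(\zeta)\cdot w_b\|_\TT^2\geq\alpha n-|J|\geq\sqrt n.
$$
The other column is independent of column $a$. The inner expectation in \eqref{eq:decouple} is therefore at most $e^{-c\sqrt n}$ in modulus.
\end{proof}

\subsection{The noise and completion of the proof}

Lemma \ref{lem:fourier} controls the high frequencies in the direction $\Lambda$. We therefore want a kernel that preserves the low frequencies and is nearly a probability density. Let $g$ be the uniform density on $[-n^{-6},n^{-6}]$, and put
$$
h(t)=e^{-n^3t^2/2}\,\frac{\sin(2n^2t)}{\pi t},\qquad\vartheta=g+h-h*g.
$$
With $\hat h(s)=\int h(t)e^{-ist}dt$, we have $\hat h(s)=\PP(|s+n^{3/2}\mathsf g|\leq2n^2)$ for a standard Gaussian $\mathsf g$. Also $1-\hat\vartheta=(1-\hat g)(1-\hat h)$. Hence
\begin{equation}\label{eq:kernel}
|1-\hat\vartheta|\leq2\ \text{ everywhere},\qquad|1-\hat\vartheta(s)|\leq2e^{-n/2}\ \text{ for }|s|\leq n^2.
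\end{equation}
Since $\|h'\|_1\leq Cn^{5/2}$, we have $\|h-h*g\|_1\leq n^{-3}$. Moreover $|\vartheta|\leq n^6$ and $\int_{|t|>1/n}|\vartheta|\leq e^{-n/4}$. Thus
$$
\mathsf m=\int_{|t|\leq1/n}|\vartheta|\in[1/2,\,1+n^{-3}].
$$
We give each coordinate of $\Gamma$ the density $\mathsf m^{-1}|\vartheta(t)|\mathbf 1\{|t|\leq1/n\}$.

\begin{proof}[Proof of Theorem \ref{thm:compare}]
Write $\mathbf F(Z)=F((u_{\delta_i}(f_i,Z))_i)$, and let $\gamma$ be an independent copy of a coordinate of $\Gamma$. We claim that for every basis vector $E$ and every shift with $\|D\|\leq K+1$,
\begin{equation}\label{eq:onestep}
\E\mathbf F(X)\leq(1+n^{-3})\,\E\mathbf F(X+\gamma E)+T^{-2}.
\end{equation}
Granting this, we apply it to each of the at most $dn^2$ coordinates in turn. At each step we condition on the noise already added, which has norm at most $1$, and absorb it into $D$. Since $(1+n^{-3})^{dn^2}\leq2$ and $2dn^2T^{-2}\leq T^{-1}$, the theorem follows.

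To prove \eqref{eq:onestep}, condition on $X^\circ$ and $X_S$. At a cost of $Te^{-cn}$, we may assume that both have norm at most $K_0$ and that Lemma \ref{lem:fourier} applies. For a matrix $Q$, let $Q^{(i)}$ denote its block belonging to $M^{(i)}$, and define
$$
\Phi(Q)=F\Big(\Big(\tfrac12\log\det M^{(i)}(X^\circ)+\tfrac12\log\max\big\{|\det(M^{(i)}(X_S)-Q^{(i)})|,\,T^{-6m}\big\}\Big)_i\Big).
$$
We multiply $\Phi$ by a $1$-Lipschitz cutoff that equals $1$ for $|Q|\leq T^4$ and vanishes for $|Q|\geq2T^4$, and we keep the name $\Phi$. Then $0\leq\Phi\leq T$, and $\Phi$ is $T^C$-Lipschitz.

Suppose that $\cK$ holds and $|t|\leq1/n$. The inverse of the Schur complement is a block of $M(X+tE)^{-1}$, so it has norm at most $T^3$. Also $|Q(x)|\leq CT^3$. Neither truncation is active, and therefore
\begin{equation}\label{eq:identity}
\Phi(Q(x)-t\Lambda)=\mathbf F(X+tE).
\end{equation}

Convolving $\Phi$ with a Gaussian of width $T^{-C}$ gives a function
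$$
\Phi_1(Q)=\int e^{i\Theta(Q)}\varphi(\Theta)\,d\Theta,\qquad\|\Phi-\Phi_1\|_\infty\leq T^{-3}.
$$
For a suitable constant $C_2$ we have $\int|\varphi|\leq T^{C_2}$ and $\int_{|\Theta|>T^{C_2}}|\varphi|\leq T^{-3}$. Now
$$
\E_x\Phi_1(Q(x))-\E_x\int\Phi_1(Q(x)-t\Lambda)\vartheta(t)\,dt=\int\varphi(\Theta)\big(1-\hat\vartheta(\Theta(\Lambda))\big)\,\E_xe^{i\Theta(Q(x))}\,d\Theta.
$$
On $|\Theta|\leq T^{C_2}$, use \eqref{eq:kernel} where $|\Theta(\Lambda)|\leq n^2$, and Lemma \ref{lem:fourier} elsewhere. The right side is then at most $CT^{C_2}e^{-c\sqrt n}+2T^{-3}=O(T^{-3})$ in modulus. Since $\Phi\geq0$, it follows that
$$
\E_x\Phi(Q(x))\leq\mathsf m\,\E_{x,\gamma}\Phi(Q(x)-\gamma\Lambda)+O(T^{-3}).
$$
Average over $X^\circ$ and $X_S$, and use \eqref{eq:identity} together with $\PP(\cK^c)\leq e^{-n}$. This gives \eqref{eq:onestep}.
\end{proof}

\section{Proof of auxiliary results}\label{sec:aux}

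\subsection{Linearizations that are invertible at a test tuple}\label{sec:lin}

We prove Proposition \ref{prop:lin}. The pencil below is the usual realization of a polynomial by its suffixes, and Step 2 is a simple instance of Cohn's weak algorithm \cite{Cohn}.

\medskip\noindent\textbf{Step 1. The pencil of one polynomial.}
Every $h\in\cR=\C\langle x_1,\dots,x_d\rangle$ has a unique expansion $h=h(0)+\sum_jx_j\partial_jh$. Let $\cB(h)$ be the span of all $\partial_{j_1}\cdots\partial_{j_t}h$ with $t\geq1$. Its nonzero elements have degree less than $\deg h$.

Let $g$ be nonconstant and put $\cB=\cB(g)$. This space contains $1$. Choose a basis $b_1=1,b_2,\dots,b_\ell$ of $\cB$ that is adapted to the filtration by degree, with $b_s(0)=0$ for $s\geq2$. For $b=\sum_s\beta_sb_s$, write $b\langle w\rangle=\sum_s\beta_sw_s$. Let $M_g$ be the complex pencil of order $\ell$ whose rows, applied to unknowns $w_1,\dots,w_\ell$, are
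$$
g(0)w_1+\sum_jx_j(\partial_jg)\langle w\rangle,\qquad w_s-\sum_jx_j(\partial_jb_s)\langle w\rangle\quad(2\leq s\leq\ell).
$$
The block with indices $2,\dots,\ell$ is triangular with unit diagonal. Setting those rows to zero gives $w_s=b_sw_1$, so the Schur complement of this block is $g$. A change in the constant term of $g$ changes only the $(1,1)$ entry of the constant coefficient.

Put $\cB_0=\{h\in\cB\oplus\C g:h(0)=0\}$, and let $\pi:\cB\oplus\C g\to\cB$ be the projection along $g$. Identify the rows of $M_g$ with the basis $g-g(0),-b_2,\dots,-b_\ell$ of $\cB_0$. The transposed coefficients of $M_g$ are then the maps $-\pi,\partial_1,\dots,\partial_d:\cB_0\to\cB$.

\medskip\noindent\textbf{Step 2. Subspaces that do not expand.}
For a subspace $U\subset\cB_0$, write $\partial U=\sum_j\partial_jU$ and $V=\pi U+\partial U$. We claim that $\dim V\geq\dim U$, and that in case of equality
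\begin{equation}\label{eq:tight}
\partial U=V,\qquad U=\{h\in\cB_0:\partial_jh\in V\text{ for all }j\}.
\end{equation}
This is clear for $U=0$. Otherwise put $W=V\oplus\C g\supset U$, and let $e$ be a nonzero element of $V$ of least degree. It also has least degree in $W$. If $e$ belonged to $U$, some $\partial_je$ would be a nonzero element of $V$ of smaller degree. So $e\notin U$, and $\dim U\leq\dim W-1=\dim V$.

Suppose that equality holds, so that $W=U\oplus\C e$. Every nonzero $h\in W$ can then be written as
\begin{equation}\label{eq:division}
h=\lambda e+\sum_jx_jv_j,\qquad\lambda\in\C,\quad v_j\in\partial U,\quad\deg v_j<\deg h.
\end{equation}
Induction on the degree gives $W\subset\cR e$. Write $h=h'e$ and cancel $e$ on the right in \eqref{eq:division}. This shows that $(\partial_jh')e=v_j\in\partial U$. Starting from $g=g'e$ and iterating, we get $\cB(g')e\subset\partial U$. The rule $\partial_j(h'e)=(\partial_jh')e+h'(0)\partial_je$ gives
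$$
\cB\subset\cB(g')e+\cB(e)\subset\partial U+\cB(e).
$$
By degree, $\cB(e)\cap\cR e=0$. Hence $\cB\cap\cR e=\partial U$. This proves that $V=\partial U$ and that $(\cB\oplus\C g)\cap\cR e=W$.

Finally, let $h\in\cB_0$ satisfy $\partial_jh\in V$ for all $j$. Then $h\in\sum_jx_j\cR e$, so $h\in W$, and we can write $h=\lambda e+u$ with $u\in U$. Both $h$ and $u$ lie in $\sum_jx_j\cR e$, while $e$ does not. Thus $\lambda=0$, and \eqref{eq:tight} follows.

\medskip\noindent\textbf{Step 3. An invertible value with $Y_0$ singular.}
Put $r=\ell+1$, and let $E_{ab}$ denote the $r\times r$ matrix units. Consider the pencil from $\cB_0\otimes\C^r$ to $\cB\otimes\C^r$ whose coefficients are
$$
\pi\otimes E_{ab}\quad(a,b<r),\qquad\partial_j\otimes E_{ab}\quad(a,b\leq r).
$$
Suppose that it has a shrunk subspace. The span of the coefficients is stable under right multiplication by $I\otimes(\operatorname{Mat}_{r-1}\oplus\operatorname{Mat}_1)$. We may therefore enlarge the subspace, without changing its image, to one of the form $(U\otimes\C^{r-1})\oplus(U'\otimes e_r)$. The image of this subspace is
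$$
\big((\pi U+\partial U+\partial U')\otimes\C^{r-1}\big)\oplus\big(\partial(U+U')\otimes e_r\big).
$$
Since $r-1=\ell\geq\dim U'$, shrinking forces $\dim(\pi U+\partial U+\partial U')\leq\dim U$. By Step 2, we then have $U'\subset U$ and $\dim\partial U=\dim U\geq\dim U'$. So the subspace is not shrunk, a contradiction.

By Fact \ref{fact:ncrank}, this pencil takes an invertible value. After transposing, we obtain a tuple $Y$ such that $M_g[Y]$ is invertible and the last row and column of $Y_0$ vanish.

\medskip\noindent\textbf{Step 4. A test tuple.}
Let finitely many nonconstant polynomials $g$ be given. By taking direct sums, we may give the tuples from Step 3 a common order. Consider the linear space of tuples of that order in which the last row and column of $Y_0$ vanish. The polynomials $\det M_g[Y]$ and $\det M_g[(\kappa_jY_j^T)_j]$ are all nonzero on this space. Choose a real point $Y$ at which none of them vanishes, and put
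$$
\tilde Y_j=\begin{pmatrix}0&Y_j\\\kappa_jY_j^T&0\end{pmatrix}.
$$
Then every $M_g[\tilde Y]$ is invertible, and $\tilde Y_0$ has two zero rows and columns. For each basis vector of $\XX_2$, perturb $(\tilde Y_j)_{j\geq1}$ on these two indices by a multiple of that vector, small enough to keep invertibility. The direct sum of $\tilde Y$ and all these perturbations is a test tuple at which every $M_g$ is invertible.

\medskip\noindent\textbf{Step 5. Products.}
Let $P^*$ be the polynomial with $P^*(Z)=P(Z)^*$, obtained by reversing words, conjugating coefficients and replacing $x_j$ by $\kappa_jx_j$. For $f\in\mathcal Q$, write $f^*f=g_t\cdots g_1$, where each $g_i$ has the form $P_p-z$ or $P_p^*-\bar z$. Start from $\bigoplus_iM_{g_i}$, and add constants between the first indices of the blocks: $-1$ in the positions $(i,i+1)$, and $\delta^2$ in the position $(t,1)$. Eliminating the triangular blocks leaves the system
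$$
g_1v_1-v_2,\quad\dots,\quad g_{t-1}v_{t-1}-v_t,\quad\delta^2v_1+g_tv_t.
$$
Eliminating $v_2,\dots,v_t$ leaves $f^*f+\delta^2$. All the pivots are $\pm1$. So the determinant of this pencil at $Z$ has modulus $e^{u_\delta(f,Z)}$, and its inverse has norm at most $C\delta^{-2}(1+\|Z\|)^C$. Let $M^{(i)}$ be the pencil for $(f_i,\delta_i)$, regarded as a real pencil of twice the order. This squares the modulus of the determinant and preserves all norms.

When all $\delta_i=0$, the pencil is block triangular with diagonal blocks $M_g$. By Step 4 it is invertible at some test tuple, and this remains true, with a uniform bound, for nearby values of the parameters $z$ and $\delta_i$. The parameters $z$ range over a compact set, and $\delta_i\leq1/n$. So finitely many test tuples and one $m$ suffice.\qed

\subsection{The semialgebraic lemmas}\label{sec:geom}

\begin{proof}[Proof of Lemma \ref{lem:tube}]
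We compare a polynomial with its derivatives, in the spirit of the strong anticoncentration estimate in \cite{Kane}. Suppose that $|\nabla^{t+1}H(x)|<|\nabla^tH(x)|/(2\eta)$ for all $0\leq t<\deg H$. Taylor's formula then shows that $H$ has no zero within distance $\eta$ of $x$. So on the event in question there are $t$ and $i$ such that $F=\nabla^tH$ satisfies $|\partial_iF|\geq L|F|$ at $x$, where $L=(2\eta\sqrt N)^{-1}$.

Restrict $F$ to a line in direction $i$ on which it is not identically zero. Almost every such line has this property. For a nonzero scalar polynomial $f$ of degree at most $b$, the set $\{|f'|\geq L|f|\}$ lies within distance $b/L$ of the roots, so it has measure at most $2b^2/L$. Take $f=\langle\mathsf g,F\rangle$ with $\mathsf g$ a standard Gaussian vector. At each point where $|F'|\geq L|F|$, we have $|f'|\geq L|f|$ with probability at least $1/2$. The set of such points therefore has measure at most $4b^2/L$. Multiply by $\rho$, and sum over $t$ and $i$.
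\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:hypersurface}]
The condition $z\in\Spec(Z)$ says that certain remainders in polynomial division vanish. So $\{(Z,z):z\in\cZ\cap\Spec(Z)\}$ is described by boundedly many polynomials of degree at most $Cn$. The set $\mathfrak B_n$ is its projection along $2qk$ real variables.

We use the elimination step of cylindrical algebraic decomposition \cite[Theorem 5.16 and Section 11.1]{BPR}. From $s$ polynomials of degree at most $b$, it produces $O(s^2b^3)$ polynomials of degree $O(b^2)$ in one variable fewer. Over any connected semialgebraic set on which the new polynomials have constant signs, the cylinder splits into graphs and bands on which the old ones have constant signs.

After $2qk$ steps we have at most $n^C$ polynomials on $\XX_n$, of degree at most $n^C$. Let $H$ be the product of those that are not identically zero. Each connected component of $\{H\neq0\}$ is either contained in $\mathfrak B_n$ or disjoint from it. The components are open and $\mathfrak B_n$ has measure zero, so $\mathfrak B_n\subset\{H=0\}$.
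\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:backward}]
(1) For each $(p,I)$, choose $|I|$ orthonormal vectors $v\in\C^n$ with $|f_{z,p,I}(Z)v|\leq\eta$. Let $V_0\subset\R^n$ be the span of all their real and imaginary parts, and put $V_t=V_{t-1}+\sum_jZ_jV_{t-1}$. Let $b$ bound the degrees of the polynomials $f_{z,p,I}$. The dimensions of $V_0\subset\dots\subset V_b$ are bounded independently of $n$, so we may treat them as fixed. We use an orthonormal basis of $V_b$ adapted to this flag.

The compression $Z^\flat$ of $Z$ to $V_b$ has the same symmetries as $Z$, and maps $V_{t-1}$ into $V_t$ for $1\leq t\leq b$. Call a tuple on $V_b$ with these two properties \emph{adapted}. Given an adapted tuple $Z^\sharp$, let $Z'\in\XX_n$ be obtained from $Z$ by adding $Z^\sharp-Z^\flat$ on $V_b$ and zero on $V_b^\perp$. Then $Z'$ agrees with $Z^\sharp$ on $V_{b-1}$. Hence
\begin{equation}\label{eq:lift}
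f(Z')v=f(Z^\sharp)v\qquad\text{whenever }\deg f\leq b\text{ and }v\in V_0\otimes\C.
\end{equation}

Let $\mathcal C$ be the set of triples $(Z^\sharp,z,\mathbf v)$, where $Z^\sharp$ is adapted with norm at most $K_0$, the point $z\in\cZ$ has all $|z_{p,i}|\leq R$, and $\mathbf v$ assigns to each $(p,I)$ an orthonormal system of $|I|$ vectors in $V_0\otimes\C$. This compact semialgebraic set does not depend on $n$. Let $\phi$ be the function on $\mathcal C$ given by the sum of all the residuals $|f_{z,p,I}(Z^\sharp)v|^2$. The \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR} gives $\dist(\cdot,\{\phi=0\})\leq C\phi^c$ on $\mathcal C$, unless $\phi$ has no zero, in which case $\phi\geq c$.

Our data define a point of $\mathcal C$ with $\phi\leq C\eta^2$. For small $\eta$, there is therefore a zero $(Z^\sharp,z',\mathbf v')$ of $\phi$ within distance $C\eta^c$. By \eqref{eq:lift} and Fact \ref{fact:kernel}, we have $z'\in\Spec(Z')$. Thus $Z'\in\mathfrak B_n$ and $\dist(Z,Z')\leq C\eta^c$.

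(2) Use the same construction with one unit vector $v$ and the residual $|(P_p(Z^\sharp)-z)v|$, but now keep $z$ fixed. For $z\in\DD$, let $\beta(z,\eta)$ be the largest distance, capped at $1$, from a pair $(Z^\sharp,v)$ with residual at most $\eta$ to the set of pairs with residual zero. We also maximize over $p$ and over the dimensions of the flag, and we put $\beta=0$ if no pair has residual at most $\eta$. The function $\beta$ is semialgebraic. By compactness, $\beta(z,\eta)\to0$ as $\eta\to0$, for each $z$.

Let $r(\eta)$ be the supremum of the numbers $r\geq0$ such that $\beta(\cdot,\eta)\geq r$ on some disc of radius $r$ in $\DD$. Then $\pi r(\eta)^3\leq\int_\DD\beta(z,\eta)\,dz\to0$. Since $r(\eta)$ is semialgebraic, it follows that $r(\eta)<\eta^c$ for small $\eta$.

Put $\mathcal S_\eta=\{z\in\DD:\beta(z,\eta)\geq\eta^c\}$. This set contains no disc of radius $\eta^c$, so it lies within distance $\eta^c$ of its boundary. It is a fiber of a fixed semialgebraic family, so its boundary lies in an algebraic curve of bounded degree. By Lemma \ref{lem:tube}, its area is at most $C\eta^c$. For $z\notin\mathcal S_\eta$, we conclude using \eqref{eq:lift}, as in (1).
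\end{proof}

\subsection{Proof of Theorem \ref{thm:simple} and Corollary \ref{cor:single}}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
Let $\mathfrak p$ be the polynomial that defines $\mathsf P$. Bre\v sar and Vol\v ci\v c \cite{BV} proved that for every nonconstant noncommutative polynomial and every sufficiently large $n$, some tuple of complex $n\times n$ matrices makes its value have $n$ distinct eigenvalues. Real matrices and Hermitian matrices are Zariski dense in $\operatorname{Mat}_n(\C)$, and the pairs $(B,B^*)$ are Zariski dense in $\operatorname{Mat}_n(\C)^2$. The discriminant of $\mathsf P$ is therefore a nonzero polynomial on $\XX_n$. Part (1) follows from Theorem \ref{thm:main} with $\cZ=\{z_1=z_2\}$.

For part (2), take $\epsilon$, $\eta=\epsilon^{A_0}$ and $\mathcal G$ as in Section \ref{sec:mainproof}. Suppose that $\mathcal G$ holds and that the eigenvalues are more than $\epsilon$ apart. For an eigenvalue $\lambda$, the function
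$$
z\mapsto\log\|(\lambda-z)(\mathsf P-z)^{-1}\|
$$
is subharmonic on $|z-\lambda|\leq\epsilon$. Its value at $\lambda$ is $\log\|\Pi_\lambda\|$, where $\Pi_\lambda$ is the spectral projection. It is at most $\log(1/\eta)$ outside a set of area $\epsilon^4n^{-3}$, and it is at most $Cn+|u_0(z)|$ on the whole disc. Averaging over the disc and using the Cauchy--Schwarz inequality gives $\|\Pi_\lambda\|\leq2/\eta$. With unit eigenvectors as the columns of $V$, we get $\operatorname{cond}(\mathsf P)\leq n\max_\lambda\|\Pi_\lambda\|\leq2n\epsilon^{-A_0}$. Part (2) follows after renaming $\epsilon$ and adjusting the constants.

For the singular values we apply Theorem \ref{thm:main} to $\mathsf P^*\mathsf P$. If all the matrices are complex, this is a nonconstant polynomial of the kind just treated. If the matrices and the coefficients are real, the discriminant of $\mathfrak p^T\mathfrak p$ is a polynomial in the entries, and it suffices to find a complex point at which it does not vanish. Start from a tuple at which $\mathfrak p$ has distinct eigenvalues. After a simultaneous conjugation, the value of $\mathfrak p$ is upper bidiagonal, with these eigenvalues on the diagonal and with superdiagonal $t,2t,\dots,(n-1)t$. As $t\to\infty$, the matrix $t^{-2}\mathfrak p^T\mathfrak p$ tends to $\operatorname{diag}(0,1,4,\dots,(n-1)^2)$, which has simple spectrum. Finally, on $\cK$, singular values within $\epsilon$ of each other have squares within $C\epsilon$.
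\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:single}]
On $\cK$ the eigenvalues and singular values are bounded. By the \L ojasiewicz inequality, $|F|\leq\epsilon$ then implies that the tuple is within $C\epsilon^c$ of $\{F=0\}$. For singular values we work inside $[0,\infty)^k$, apply Theorem \ref{thm:main} to $A^*A$, and take $\cZ=\{(\sigma_i^2)_i:\sigma_i\geq0,\ F(\sigma)=0\}$. It remains to check that each relation has measure zero.

For eigenvalues, a generic real diagonal matrix is an example in which the relation fails. For singular values, and for polynomials involving conjugates, we use that the singular values of the Gaussian ensembles, and the eigenvalues of the complex Ginibre ensemble, have joint densities.

For the last assertion, take $\cZ=\{|z_1|=|z_2|,\ \Im z_1\geq0,\ \Im z_2\geq0\}$. The real monic polynomials of degree $n$ with two roots in this relation form a null set. The map sending a real matrix to its characteristic polynomial is polynomial and onto. It is therefore a submersion almost everywhere, and it pulls null sets back to null sets.
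\end{proof}

\end{document}
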